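\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

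\begin{document}

\title[Symplectic universality for the NLKG]{Symplectic universality for the cubic nonlinear Klein-Gordon equation on $\bT^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the maps obtained by restricting the flow of the defocusing cubic Klein-Gordon equation on $\bT^3$ to a ball in the critical phase space $H^{1/2}\times H^{-1/2}$ and rescaling. We show that every symplectic embedding of a finite dimensional ball, in any dimension, is approximated in $C^r$ by such a map. The approximation holds on a full, infinite dimensional ball whose evolution stays arbitrarily close to the zero solution. This yields a converse to non-squeezing: among balls with uniform Strichartz bounds, the only constraints on the low frequencies of the rescaled flow are those of finite dimensional symplectic topology. In particular, two Fourier modes can be confined to a set of arbitrarily small relative volume. The proofs combine a long-time Strichartz estimate, an averaging theorem at the critical regularity, and a control argument in which the controls are beats between high-frequency waves contained in the initial data.
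\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behavior of the flow $\Phi(t)$ of
\begin{equation}\label{equ:nlkg}
\left\{\begin{aligned}
&u_{tt}-\Delta u+u+u^3=0,\qquad u:\bR\times\bT^3\to\bR,\\
&(u,u_t)\big|_{t=0}\in\cH^{1/2},
\end{aligned}\right.
\end{equation}
where $\cH^\alpha=H^\alpha(\bT^3)\times H^{\alpha-1}(\bT^3)$. The space $\cH^{1/2}$ has two roles. It is the space on which the symplectic form of the equation is bounded and strongly non-degenerate, and it is the scaling-critical space for the cubic nonlinearity in three dimensions.

\medskip
Kuksin \cite{Kuk} was the first to use symplectic topology to restrict the motion of energy among the Fourier modes of a Hamiltonian PDE. For flows which are compact perturbations of linear ones, he proved the analogue of Gromov's non-squeezing theorem \cite{Gromov}: the flow cannot take a ball of radius $R$ into a set on which one Fourier mode is confined to a smaller disc. The same conclusion was later obtained for subcritical Klein-Gordon equations \cite{B95}, the cubic NLS on the circle \cite{B94} and on the plane \cite{KVZ}, and the periodic KdV equation \cite{CKSTT05}. For \eqref{equ:nlkg}, Mendelson \cite{Men} proved a local-in-time result, and proved non-squeezing for all times under uniform Strichartz bounds. Such results depend on the equation, since Abbondandolo \cite{Ab} has recently constructed a smooth symplectomorphism of Hilbert space which squeezes a ball.

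These theorems import one obstruction from finite dimensions, and they leave open how far that obstruction is from describing the flow. One might expect it to be very far. The equation is a single autonomous system with no parameters, it is local, it conserves energy and momentum, and near the origin it is almost linear. Further rigidity is indeed known for as long as the image of the ball remains convex, for Abbondandolo and Majer \cite{AM} then bound from below the volume of its projection onto any finite number of modes. We show that over long times no further rigidity survives, even in an arbitrarily small neighborhood of the zero solution.

\subsection{Statement of main results}
We identify $\cH^{1/2}$ with $H=L^2(\bT^3;\bC)$ by the isometry
\[
(u,u_t)\longmapsto z=\langle\nabla\rangle^{1/2}u+i\langle\nabla\rangle^{-1/2}u_t,
\]
which takes the symplectic form of \eqref{equ:nlkg} to the standard one. Let $\Pi_n$ be the projection onto frequencies $|k|\le n$, let $\Pi_n^\perp=I-\Pi_n$, and let $E_n=\Pi_nH$. We write $\B_R(u_*)$ for the closed ball in $H$ with center $u_*$ and radius $R$, and we set $\B_R=\B_R(0)$ and $\B=\B_1$.

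\begin{thm}\label{thm:main}
Let $n,r\ge0$ be integers, let $\delta>0$, and let $\psi$ be a smooth symplectic embedding into $E_n$ of a neighborhood of $\B\cap E_n$ in $E_n$. There exist $s_0,R_0,C>0$ such that for every $0<R\le R_0$ there are
\begin{itemize}
\item a time $T$ with $|T-s_0R^{-2}|\le C$,
\item trigonometric polynomials $u_*,u^*$ with $\Pi_nu_*=\Pi_nu^*=0$,
\item a unitary Fourier multiplier $\Theta$,
\end{itemize}
with the following properties.
\begin{enumerate}
\item[(i)] Every solution of \eqref{equ:nlkg} with data in $\B_R(u_*)$ exists on $[0,T]$, and its $\cH^{1/2}$ norm is at most $CR^{1/3}|\log R|^{1/2}$ there. Moreover, $u_*\to0$ in $\cH^\alpha$ as $R\to0$, for every $\alpha<3/4$.
\item[(ii)] As functions of $v\in\B$,
\begin{equation}\label{equ:main}
\Bigl\|\frac{\Phi(T)(u_*+Rv)-u^*}{R}-\psi(\Pi_nv)-\Theta\,\Pi_n^\perp v\Bigr\|_{C^r(\B;H)}\le\delta.
\end{equation}
\end{enumerate}
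\end{thm}

In other words, the flow applies the prescribed map to the low modes of the ball and only rotates the phases of the other modes, up to an error $\delta$. No hypothesis on the solutions is needed.

\begin{rmk}
It is essential that \eqref{equ:main} holds on all of $\B$. A finite dimensional slice of $\B$ carries no symplectic obstruction, since it can be moved into a thin cylinder by exchanging two modes. The full ball, on the other hand, contains data which concentrate at arbitrarily small scales. We have to follow these data for a time of order $R^{-2}$ at the critical regularity.
\end{rmk}

\begin{rmk}
Turaev \cite{Tur} calls a map universal if its renormalized iterates are dense among symplectic maps. This holds for a generic area-preserving map with an elliptic point \cite{GT}. Universality has also been established for certain steady Euler flows \cite{BFP} and for a family of models in celestial mechanics \cite{GM}. For wave equations, Tao \cite{Tao} embeds a large class of flows into systems whose potential is chosen for the purpose. For fixed semilinear equations, the closest results known to us construct particular motions, such as energy cascades \cite{CKSTT10} and chaotic-like exchanges among resonant modes \cite{GGMP}. In Theorem \ref{thm:main} the equation is fixed, all dimensions occur, and the renormalization consists only of translations and a dilation.
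\end{rmk}

To state the converse to non-squeezing, we need the truncated equation
\begin{equation}\label{equ:trunc}
(u_N)_{tt}-\Delta u_N+u_N+P_N(P_Nu_N)^3=0,
\end{equation}
where $P_N$ is a smooth cutoff to frequencies $\lesssim N$. We denote its flow by $\Phi_N$.

\begin{defn}
A triple $(u_*,R,T)$ is \emph{regular} if there is a constant $A$ such that, for all data in $\B_R(u_*)$, the solution of \eqref{equ:nlkg} exists on $[0,T]$ and
\[
\|u\|_{L^4([0,T]\times\bT^3)}+\sup_{N\ge A}\|P_Nu_N\|_{L^4([0,T]\times\bT^3)}\le A.
\]
\end{defn}

This is the hypothesis of the global non-squeezing theorem of \cite{Men}, imposed only for large $N$. Consider two families of maps from $\B$ to $E_n$:
\begin{align*}
\cF_n&=\bigl\{v\mapsto R^{-1}\Pi_n\Phi(T)(u_*+Rv):\ (u_*,R,T)\text{ regular}\bigr\},\\
\cG_n&=\bigl\{v\mapsto\Pi_n\psi(\Pi_mv):\ m\ge n,\ \psi\text{ a symplectomorphism of }E_m\bigr\}.
\end{align*}
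The second family makes no reference to the equation.

\begin{thm}\label{thm:closure}
For every $n$, the families $\cF_n$ and $\cG_n$ have the same closure in the topology of uniform convergence on $\B$. The closure of $\cF_n$ does not change if we only allow balls whose evolution stays in a prescribed neighborhood of the origin.
\end{thm}

The inclusion $\cF_n\subset\overline{\cG_n}$ follows from the approximation theorem of \cite{Men}, and together with Gromov's theorem it gives non-squeezing. The new statement is the reverse inclusion. It settles which sets can contain the low-frequency projection of the image of a ball. For $S\subset E_n$ with $\delta$-neighborhood $S_\delta$, the following are equivalent:
\begin{enumerate}
\item[(a)] for each $\delta>0$ there is a regular triple with $\Pi_n\Phi(T)(\B_R(u_*))\subset R\,S_\delta$;
\item[(b)] for each $\delta>0$ there is $m\ge n$ such that the closed unit ball of $E_m$ embeds symplectically in $S_\delta\times\Pi_n^\perp E_m$.
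\end{enumerate}
We record two ways in which non-squeezing cannot be strengthened.

\begin{cor}\label{cor:main}
Let $\delta>0$.
\begin{enumerate}
\item[(i)] Let $V\subset E_n$ be a complex subspace of dimension $d\ge2$, with orthogonal projection $\Pi_V$. For every sufficiently small $R$ there is a regular triple with
\[
\operatorname{vol}_{2d}\bigl(\Pi_V\Phi(T)(\B_R(u_*))\bigr)\le\delta R^{2d}.
\]
\item[(ii)] Let $e\in E_n$ be a unit vector and let $\nu$ be a Borel probability measure on $\B$. For every sufficiently small $R$ there is a regular triple with
\[
\nu\bigl\{v:\ |\langle\Phi(T)(u_*+Rv),e\rangle|>\delta R\bigr\}<\delta.
\]
\end{enumerate}
In both cases the evolution of the ball tends to the origin as $R\to0$.
\end{cor}

Part (i) shows that the middle-dimensional bound of \cite{AM} does not persist for \eqref{equ:nlkg} over long times. Part (ii) shows that no fixed probability measure on the ball satisfies a non-squeezing estimate that is uniform in the center and the time.

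\begin{rmk}
The center $u_*$ and the threshold $R_0$ depend on $\psi$, $r$ and $\delta$. We make no claim about a prescribed ball, and we do not address global well-posedness for large data in $\cH^{1/2}$. Also, $u^*$ need not be close to $u_*$ on the scale $R$. Thus \eqref{equ:main} describes a transition map over a finite time, and it does not produce invariant sets.
\end{rmk}

\subsection{Overview of Proof}

\subsubsection{Averaging at the critical regularity}
Solutions of size $\eps$ should follow a resonant system on the time scale $\eps^{-2}$; see \cite{HKM} for results of this type. In the critical space, iteration of the unit-time Strichartz estimate only reaches a small multiple of $\eps^{-2}$. We show that a high-frequency free wave cannot concentrate during a fixed fraction of a long time interval (Proposition \ref{prop:long}). This is in the spirit of the extinction lemma of Ionescu and Pausader \cite{IP}. It implies that the resonant vector field is a uniform limit of finite dimensional ones, and that averaging is valid in the critical norm up to any multiple of $\eps^{-2}$.

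\subsubsection{Controls contained in the data}
We place in $u_*$ pairs of plane waves of amplitude comparable to $\eps$, with nearby frequencies of size about $\eps^{-4/3}$. These waves are small in $\cH^{1/2}$, and they evolve freely to the accuracy we need. Through the cubic term, each pair acts on the rest of the solution as a traveling potential. We tune the potential so that it couples exactly two low modes, with a prescribed slow modulation. The result is a resonant system with arbitrary time-dependent couplings along the edges of a connected graph on $\bZ^3$ (Propositions \ref{prop:average} and \ref{prop:mass}). The use of such a graph is familiar from bilinear quantum control \cite{BCCS}.

\subsubsection{Reachable maps}
The couplings generate all unitary maps of finitely many modes. Averaging the resonant Hamiltonian over large unitary groups removes every interaction except the self-interaction of the constant mode. A mode with large amplitude then serves as a reservoir which turns small rotations into translations. Finally, unitary maps, translations and one quartic flow generate all Hamiltonian diffeomorphisms. This last principle is due to Lloyd and Braunstein \cite{LB} in the quantum setting, and related results for shears appear in \cite{Tur,BT,KPS}. We prove the version we need, in which the quartic flow only runs forward, by the saturation method of control theory \cite{Jur}.

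\subsubsection*{Notation}
We give $\bT^3=(\bR/2\pi\bZ)^3$ its normalized measure. We write $\Lambda=\langle\nabla\rangle$, $D=\Lambda^{-1}$, $\omega_k=(1+|k|^2)^{1/2}$, $e_k=e^{ik\cdot x}$ and $y_k=\langle y,e_k\rangle$. The Hermitian product is linear in its first argument, and $\|\cdot\|$ is the norm of $H$. We set $P_N=\chi(|\nabla|/N)$, where $0\le\chi\le1$ is smooth, equal to $1$ on $[0,1]$ and supported in $[0,2]$. These operators are uniformly bounded on $L^p$.

\subsubsection*{Organization of Paper}
Section \ref{sec:phase} sets up the phase space, and Section \ref{sec:prelim} collects analytic and arithmetic preliminaries. Section \ref{sec:long} contains the long-time Strichartz estimate. We derive the controlled resonant system in Section \ref{sec:approx} and study the maps it can reach in Section \ref{sec:reach}. The main results are proved in Section \ref{sec:proofs}. Two standard approximation lemmas are proved in Appendix \ref{app}.

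\section{The symplectic phase space}\label{sec:phase}

A real function $h$ on $H$ has Hamiltonian vector field $X_h=-i\nabla h$, where the gradient is taken with respect to $\Re\langle\cdot,\cdot\rangle$. Equations \eqref{equ:nlkg} and \eqref{equ:trunc} become
\begin{equation}\label{equ:z}
z_t=-i\Lambda z-i\Lambda^{-1/2}P(Pu)^3,\qquad u=\Lambda^{-1/2}\Re z,
\end{equation}
with $P=I$ and $P=P_N$, respectively. The Hamiltonian is $\frac12\|\Lambda^{1/2}z\|^2+\frac14\int(Pu)^4$. For $m\ge2N$, the flow $\Phi_N$ is the product of a complete Hamiltonian flow on $E_m$ and the free flow on $E_m^\perp$. We denote the free wave associated with $y\in H$ by
\[
\cU y(t)=\Lambda^{-1/2}\Re\bigl(e^{-it\Lambda}y\bigr).
\]

Let $V$ be $H$ or $E_n$. We let $\cM(V)$ be the Fr\'echet space of smooth maps $g:V\to V$ for which all the seminorms
\[
\|g\|_{r,\rho}=\max_{0\le j\le r}\ \sup_{\|y\|\le\rho}\|d^jg(y)\|
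\]
are finite. Composition is continuous in $\cM(V)$. For polynomial maps of degree at most three, polarization gives
\begin{equation}\label{equ:poly}
\|g\|_{r,\rho}\le C_{r,\rho}\|g\|_{0,\rho}.
\end{equation}
We call $X\in\cM(H)$ \emph{almost finite dimensional} if $\Pi_K\circ X\circ\Pi_K\to X$ uniformly on bounded sets as $K\to\infty$.

We will use the extension after restriction principle \cite[Appendix A]{Sch}. It states that a symplectic embedding into $E_n$ of a neighborhood of a closed ball in $E_n$ agrees on that ball with the time-one map of a compactly supported, time-dependent Hamiltonian.

\section{Preliminaries}\label{sec:prelim}

\subsection{Strichartz estimates}
The following estimate is classical. It is obtained from the Euclidean estimate \cite{GV,KT} by finite speed of propagation; see also \cite{Men}.

\begin{prop}\label{prop:str}
If $z_t=-i\Lambda z+\Lambda^{-1/2}F$ on an interval $I\ni t_0$ of length at most $L$, then
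\[
\sup_{t\in I}\|z(t)\|+\|\Lambda^{-1/2}z\|_{L^4(I\times\bT^3)}\le C_L\bigl(\|z(t_0)\|+\|F\|_{L^{4/3}(I\times\bT^3)}\bigr).
\]
\end{prop}

Solutions of \eqref{equ:z} are always understood to have $z\in C_tH$ and $u\in L^4_{t,x}$. They are unique by Proposition \ref{prop:str}. We use the time-averaged norm
\[
\|f\|_I=\Bigl(\frac1{|I|}\int_I\int_{\bT^3}|f|^4\Bigr)^{1/4}.
\]
Summing over unit intervals gives
\begin{equation}\label{equ:avg}
\|\cU y\|_I\le C\|y\|\qquad\text{for }|I|\ge1.
\end{equation}

\subsection{Arithmetic preliminaries}
A pair $(k,l)$ of lattice points with $\omega_k>\omega_l$ is called \emph{simple} if the equations
\[
k'-l'=k-l,\qquad\omega_{k'}-\omega_{l'}=\omega_k-\omega_l
\]
have no solution in $\bZ^3\times\bZ^3$ other than $(k',l')=(k,l)$.

\begin{lem}\label{lem:simple}
The graph on $\bZ^3$ whose edges are the simple pairs is connected.
\end{lem}

\begin{proof}
Each $\omega_k$ is a positive integer times the square root of a squarefree integer, and distinct such roots are linearly independent over $\mathbb Q$. Suppose that exactly one of $\omega_k,\omega_l$ is an integer. Then the relation $\omega_{k'}+\omega_l=\omega_k+\omega_{l'}$ forces $|k'|=|k|$ and $|l'|=|l|$.

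It follows that $(k,0)$ is simple when $\omega_k\notin\bZ$. Now let $\omega_k=m\ge2$ be an integer. Then $\omega_{2k}^2=4m^2-3$ lies strictly between $(2m-1)^2$ and $(2m)^2$, so $\omega_{2k}\notin\bZ$. The conditions $|l'|=|k|$ and $|l'+k|=2|k|$ imply $l'=k$, so $(2k,k)$ is simple. Every lattice point is therefore joined to $0$ by at most two edges.
\end{proof}

The next lemma produces high-frequency waves with a prescribed beat. We need an error that is $o(\lambda^{-1})$, and we obtain it by the greedy approximation by sums of two squares from \cite{BC}.

\begin{lem}\label{lem:beat}
Let $\kappa\in\bZ^3\setminus\{0\}$. For every $0<\tau<|\kappa|$ and every large $\lambda$ there is $\xi\in\bZ^3$ with
\[
|\xi|=\lambda+O(1),\qquad\omega_{\xi+\kappa}-\omega_\xi=\tau+O(\lambda^{-3/2}).
\]
The constants are uniform for $\tau$ in compact subsets of $(0,|\kappa|)$.
\end{lem}

\begin{proof}
Choose an integer $a$ such that
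\[
\Omega:=\frac{(2a+1)|\kappa|^2-\tau^2}{2\tau}=\lambda+O(1).
\]
Then $Q:=\Omega^2-1-a^2|\kappa|^2=(1-\tau^2/|\kappa|^2)\lambda^2+O(\lambda)$ is positive.

Fix non-zero $f_1,f_2\in\bZ^3$ orthogonal to each other and to $\kappa$. Let $b_1$ be the largest integer with $b_1^2|f_1|^2\le Q$. The remainder is $O(\lambda)$. Approximating the remainder by $b_2^2|f_2|^2$ in the same way leaves an error $O(\lambda^{1/2})$. For $\xi=a\kappa+b_1f_1+b_2f_2$ we thus have
\[
\omega_\xi=\Omega+O(\lambda^{-1/2}),\qquad\omega_{\xi+\kappa}^2=\omega_\xi^2+2\tau\Omega+\tau^2.
\]
The function $x\mapsto(x^2+2\tau\Omega+\tau^2)^{1/2}-x$ equals $\tau$ at $x=\Omega$, and its derivative near $\Omega$ is $O(\lambda^{-1})$. This gives the claim.
\end{proof}

\section{A long-time Strichartz estimate}\label{sec:long}

\begin{prop}\label{prop:long}
There is an absolute constant $C$ with the following property. For every $L\ge1$ there is $K(L)$ such that
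\[
\|\cU y\|_I\le CL^{-1/12}\|y\|\qquad\text{whenever }|I|\ge L\text{ and }\Pi_{K(L)}y=0.
\]
\end{prop}

\begin{proof}
By translation and subdivision we may take $I=[0,L]$. Let $0\le\varphi\le1$ be smooth, supported in $(1/4,4)$ and equal to $1$ on $[1/2,2]$. Set $S_\lambda=\varphi(|\nabla|/\lambda)e^{-it\Lambda}$. The Littlewood-Paley inequality gives $\|\sum f_\lambda\|_{L^4}^2\lesssim\sum\|f_\lambda\|_{L^4}^2$ for a dyadic decomposition. It is therefore enough to show that
\begin{equation}\label{equ:dyadic}
\|S_\lambda\|^2_{L^2\to L^4(I\times\bT^3)}\lesssim\lambda L^{1/3}\qquad\text{for }\lambda\ge\lambda_0(L).
\end{equation}
All implicit constants in this proof are absolute.

By Poisson summation, the convolution kernel of $S_\lambda S_\lambda^*$ is
\[
\cK_\lambda(t,x)=\sum_{m\in\bZ^3}G_\lambda(t,x+2\pi m),\qquad
G_\lambda(t,x)=\lambda^3\int_{\bR^3}b(|\xi|)e^{i\lambda(x\cdot\xi-t|\xi|)}\,d\xi,
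\]
where
\[
b(\varrho)=\varphi(\varrho)^2\exp\Bigl(\frac{-it/\lambda}{(\varrho^2+\lambda^{-2})^{1/2}+\varrho}\Bigr).
\]
For $|t|\le L\le\lambda$, all derivatives of $b$ are uniformly bounded. Integrating over the sphere and then by parts in $\varrho$ gives the usual bound for the wave kernel,
\[
|G_\lambda(t,x)|\lesssim\frac{\lambda^3}{1+\lambda|t|}\bigl(1+\lambda\bigl||x|-|t|\bigr|\bigr)^{-4}.
\]
Hence
\begin{equation}\label{equ:kernel}
\|\cK_\lambda(t)\|_{L^\infty}\lesssim\frac{\lambda^2n_\lambda(t)}{|t|},\qquad
n_\lambda(t)=\sup_x\sum_m\bigl(1+\lambda\bigl||x+2\pi m|-|t|\bigr|\bigr)^{-4}.
\end{equation}
We have $n_\lambda(t)\lesssim1$ for $|t|\le1$, and $n_\lambda(t)\le C_L$ for $|t|\le L$.

The supremum in \eqref{equ:kernel} may be taken over a compact set. By passing to a convergent subsequence of maximizers, we see that $\limsup_{\lambda\to\infty}n_\lambda(t)\le n(t)$. Here $n(t)$ is the largest number of points of $2\pi\bZ^3$ on a sphere of radius $|t|$ with arbitrary center.

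Only countably many numbers are circumradii of non-degenerate lattice tetrahedra. For any other value of $|t|$, the lattice points on such a sphere are coplanar, so they lie on a circle of radius $\varrho\le|t|$. Three of them in an arc of length $\ell$ span a triangle of area at most $\ell^3/(4\varrho)$. This area is bounded below by an absolute constant, so $\ell\gtrsim\varrho^{1/3}$. Thus $n(t)\lesssim|t|^{2/3}$ for almost every $|t|\ge1$. By the reverse Fatou lemma,
\begin{equation}\label{equ:far}
\int_{1\le|t|\le L}\|\cK_\lambda(t)\|_{L^\infty}\,dt\lesssim\lambda^2L^{2/3}\qquad\text{for }\lambda\ge\lambda_0(L).
\end{equation}

Convolution with $\cK_\lambda(t)$ has norm at most $1$ on $L^2$. By interpolation, its norm from $L^{4/3}$ to $L^4$ is at most $\|\cK_\lambda(t)\|_{L^\infty}^{1/2}$. For $|t|\le1$ this is $\lesssim\lambda|t|^{-1/2}$, and we apply the Hardy-Littlewood-Sobolev inequality in time. For $1\le|t|\le L$ we apply Young's inequality and \eqref{equ:far}. Together these bound $S_\lambda S_\lambda^*:L^{4/3}_{t,x}\to L^4_{t,x}$ by a constant times $\lambda L^{1/3}$, which is \eqref{equ:dyadic}.
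\end{proof}

We can now construct the resonant Hamiltonians on all of $H$. For a trigonometric polynomial $y$, let
\[
h_\res(y)=\frac3{32}\sum\frac{y_{k_1}\overline{y_{k_2}}\,y_{k_3}\overline{y_{k_4}}}{(\omega_{k_1}\omega_{k_2}\omega_{k_3}\omega_{k_4})^{1/2}},
\]
where the sum is over
\[
k_1+k_3=k_2+k_4,\qquad\omega_{k_1}+\omega_{k_3}=\omega_{k_2}+\omega_{k_4}.
\]
Let $h_*$ be the part of this sum in which also $\omega_{k_1}^{-1}+\omega_{k_3}^{-1}=\omega_{k_2}^{-1}+\omega_{k_4}^{-1}$.

\begin{lem}\label{lem:res}
The functions $h_\res$ and $h_*$ extend to continuous quartic polynomials on $H$. They are invariant under $y\mapsto e^{i\theta}y$, and their vector fields $X_\res$ and $X_*$ are almost finite dimensional. Moreover:
\begin{enumerate}
\item[(i)] On each $E_K$, the coefficients of the polynomial $\frac14\|\cU y\|_I^4$ differ from those of $h_\res$ by $O_K(|I|^{-1})$.
\item[(ii)] The average of $e^{isD}X_\res e^{-isD}$ over $s\in I$ converges to $X_*$ in $\cM(H)$ as $|I|\to\infty$, uniformly in the position of $I$.
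\item[(iii)] $X_*(\zeta e_0)=-\frac{3i}8|\zeta|^2\zeta e_0$ for $\zeta\in\bC$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\cU y=\Re\phi$ with
\begin{equation}\label{equ:phi}
\phi=\sum_k\omega_k^{-1/2}y_ke^{i(k\cdot x-\omega_kt)}.
\end{equation}
After integration in $x$, the terms $\phi^4$ and $\phi^3\bar\phi$ have only non-zero time frequencies, because $\omega_{k_1+k_2+k_3}<\omega_{k_1}+\omega_{k_2}+\omega_{k_3}$. The term $|\phi|^4$ gives (i).

The symmetric four-linear form of $h_\res$ is therefore the long-time average of $\frac14\int\prod_{j=1}^4\cU y^{(j)}$. By H\"older's inequality and \eqref{equ:avg}, it is bounded by $C\prod\|y^{(j)}\|$. By Proposition \ref{prop:long}, the bound improves by a factor $L^{-1/12}$ if one argument is orthogonal to $E_{K(L)}$. So $h_\res$ extends to $H$, and $X_\res$ is almost finite dimensional.

The form of $h_\res\circ e^{-isD}$ satisfies the same two bounds, uniformly in $s$. Its average in $s$ converges to the form of $h_*$ on each $E_K$. Together with \eqref{equ:poly}, this gives (ii) and the assertions about $h_*$. The phase invariance and (iii) can be read off from the sum.
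\end{proof}

\section{Approximation of the flow by a controlled resonant system}\label{sec:approx}

A \emph{control} $c$ is a finite family of bounded measurable functions $c_{kl}(s)$, indexed by simple pairs. Its Hamiltonian is
\[
h_c(s,y)=\sum\Re\bigl(c_{kl}(s)y_k\overline{y_l}\bigr).
\]
We call $c$ \emph{trigonometric} if
\begin{equation}\label{equ:trig}
h_c(s,y)=\sum_{j=1}^J\Re\bigl(\gamma_je^{i\sigma_js}y_{k_j}\overline{y_{l_j}}\bigr)
\end{equation}
with $\gamma_j\in\bC$, $\sigma_j\in\bR$ and simple pairs $(k_j,l_j)$, which may be repeated. In that case we put
\[
M(c)=2\sum_j|\gamma_j|(\omega_{k_j}\omega_{l_j})^{1/2}.
\]
Let $F_{c,\mu}(s)$ and $F_c^*(s)$ be the flows, starting at $s=0$, of
\[
h_{c,\mu}=h_\res+\tfrac\mu2\langle Dy,y\rangle+h_c\qquad\text{and}\qquad h_*+h_c,
\]
respectively. By phase invariance these flows preserve the norm. They are therefore global and belong to $\cM(H)$.

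\subsection{The averaging theorem}
Set $\lambda_\eps=\eps^{-4/3}\log(1/\eps)$.

\begin{prop}\label{prop:average}
Let $c$ be trigonometric, and let $\mu\ge M(c)$. For small $\eps>0$ there are trigonometric polynomials $w_\eps$, with spectrum in $\lambda_\eps/2\le|k|\le C\lambda_\eps$ and $\|w_\eps\|_{\cH^\alpha}\le C_\alpha\lambda_\eps^\alpha$, such that the following holds.

Fix $s_1,\rho>0$ and $r\ge0$. Let $P=I$, or $P=P_N$ with $N\ge C\lambda_\eps$. If $\eps$ is small enough, then for every $y^0\in\B_\rho$ the solution of \eqref{equ:z} with data $\eps(w_\eps+y^0)$ exists on $[0,s_1\eps^{-2}]$. If we write it as
\[
z(t)=\eps e^{-it\Lambda}\bigl(w_\eps+y(t)\bigr)
\]
and regard $y(t)$ as a function of $y^0$, then
\[
\sup_{0\le t\le s_1\eps^{-2}}\bigl\|y(t)-F_{c,\mu}(\eps^2t)\bigr\|_{r,\rho}\longrightarrow0\qquad\text{as }\eps\to0,
\]
uniformly in $P$. For fixed $\eps$, the $L^4_{t,x}$ norm of $Pu$ on this interval is bounded uniformly in $y^0$ and $P$.
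\end{prop}

\begin{proof}
\emph{Step 1: The high-frequency waves.}
With the notation of \eqref{equ:trig}, let $\kappa_j=k_j-l_j$ and $\tau_j=\omega_{k_j}-\omega_{l_j}$. Then $0<\tau_j<|\kappa_j|$. Since $\lambda_\eps^{-3/2}=o(\eps^2)$, Lemma \ref{lem:beat} provides lattice points $\xi_j$ with
\begin{equation}\label{equ:tune}
|\xi_j|=4^j\lambda_\eps+O(1),\qquad
\tau_j^\eps:=\omega_{\xi_j+\kappa_j}-\omega_{\xi_j}=\tau_j+\sigma_j\eps^2+o(\eps^2).
\end{equation}
Choose also $\xi_0\in\bZ^3$ with $|\xi_0|=\lambda_\eps+O(1)$. Choose $a_j\ge0$ and $\theta_j\in\bR$ such that
\begin{equation}\label{equ:amp}
\tfrac34a_j^2e^{-i\theta_j}=\gamma_j(\omega_{k_j}\omega_{l_j})^{1/2}\quad(j\ge1),\qquad
\tfrac12a_0^2+\sum_{j\ge1}a_j^2=\tfrac23\mu.
\end{equation}
This is possible because $\mu\ge M(c)$. Put
\[
w_\eps=a_0\omega_{\xi_0}^{1/2}e_{\xi_0}+\sum_{j=1}^Ja_j\bigl(\omega_{\xi_j}^{1/2}e_{\xi_j}+e^{i\theta_j}\omega_{\xi_j+\kappa_j}^{1/2}e_{\xi_j+\kappa_j}\bigr).
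\]
Then $W=\cU w_\eps$ is a sum of cosines with amplitudes $a_j$. In particular $\|W\|_{L^\infty}\le C$ and $PW=W$.

Each spatial frequency of $W$ has the form $\pm\xi_j+O(1)$. By the lacunarity in \eqref{equ:tune}, a sum of at most three such frequencies has length at least $\lambda_\eps/4$, unless it consists of two terms with the same $j$ and opposite signs. So $W$ and $W^3$ have no frequencies below $\lambda_\eps/4$, and the part of $W^2$ below $\lambda_\eps/4$ is
\begin{equation}\label{equ:V}
V=\tfrac23\mu+\sum_{j=1}^Ja_j^2\cos(\kappa_j\cdot x-\tau_j^\eps t+\theta_j).
\end{equation}

\emph{Step 2: One time step.}
Fix $L\ge1$, let $\rho'=\rho+1$, and let $I=[t_0,t_0+L]$. With $Y(t)=\Lambda^{-1/2}\Re(e^{-it\Lambda}y(t))$, the equation for $y$ is
\[
y(t)=y(t_0)-i\eps^2\int_{t_0}^te^{it'\Lambda}\Lambda^{-1/2}P(W+PY)^3\,dt'.
\]
Consider the Banach space with norm $\sup_I\|y(t)\|+\|Y\|_{L^4(I\times\bT^3)}$. By Proposition \ref{prop:str}, the integral term is a cubic polynomial map on this space with coefficients of size $O_L(\eps^2)$.

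For small $\eps$ and $y(t_0)\in\B_{\rho'}$, the contraction principle gives a solution which differs from the constant function $y(t_0)$ by $O_L(\eps^2)$ in this norm. We substitute this estimate into the integral. The map $g_I:y(t_0)\mapsto y(t_0+L)$ then satisfies
\begin{equation}\label{equ:step}
\bigl\|g_I-\id-\eps^2L\,X_{h_I}\bigr\|_{r,\rho'}\le C_L\eps^4,\qquad h_I(y)=\tfrac14\|W+\cU Py\|_I^4.
\end{equation}
At intermediate times the map $y(t_0)\mapsto y(t)$ is within $C_L\eps^2$ of the identity in the same seminorm. The bounds on the derivatives follow by differentiating the fixed point equation. The constants do not depend on $t_0$, $P$ or $\eps$.

\emph{Step 3: The averaged vector field.}
We claim that for every $\eta>0$ there is $L$ such that, for all sufficiently small $\eps$,
\begin{equation}\label{equ:claim}
\bigl\|X_{h_I}-X_{h_{c,\mu}(\eps^2t_0,\cdot)}\bigr\|_{r,\rho'}\le\eta\qquad\text{for }0\le t_0\le s_1\eps^{-2}.
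\end{equation}
By \eqref{equ:poly} it is enough to treat $r=0$. For $\|y\|\le\rho'$ and $\|\zeta\|\le1$ we have
\[
\Re\langle\nabla h_I(y),\zeta\rangle=\frac1L\int_I\int_{\bT^3}(W+\cU Py)^3\,\cU P\zeta.
\]
Take $L_0$ large, $K\ge K(L_0)$ and $L\ge L_0$. For small $\eps$ we have $P=I$ on $E_K$, so $Py-\Pi_Ky$ and $P\zeta-\Pi_K\zeta$ are orthogonal to $E_K$. We use H\"older's inequality, \eqref{equ:avg}, Proposition \ref{prop:long} and the bound on $\|W\|_{L^\infty}$. They show that replacing $y,\zeta$ by $\Pi_Ky,\Pi_K\zeta$ changes the integral by $O(L_0^{-1/12})$, uniformly in $L$, $t_0$ and $\eps$.

For large $K$, the same replacement also has an arbitrarily small effect on $\Re\langle\nabla h_{c,\mu}(s,y),\zeta\rangle$, uniformly in $s$. This follows from Lemma \ref{lem:res} and the compactness of $D$. We fix $L_0$ and $K$ so that both errors are small and $E_K$ contains all modes occurring in $c$. It remains to compare the coefficients of the polynomials $h_I$ and $h_{c,\mu}$ on $E_K$, apart from the constant term.

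Let $y\in E_K$, and let $\eps$ be so small that $\lambda_\eps>12K$. By Step 1,
\[
h_I(y)=h_I(0)+\tfrac14\|\cU y\|_I^4+\frac3{2L}\int_I\int_{\bT^3}V\,(\cU y)^2.
\]
The quartic term is $h_\res+O_K(L^{-1})$ by Lemma \ref{lem:res}(i). In the quadratic term we write $(\cU y)^2=\frac12|\phi|^2+\frac12\Re\phi^2$, with $\phi$ as in \eqref{equ:phi}. The space-time frequencies of $\phi^2$ satisfy $\omega_k+\omega_l>|k+l|$. They cannot equal $(0,0)$ or $\pm(\kappa_j,\tau_j)$.

Since $(k_j,l_j)$ is simple, the only frequencies of $|\phi|^2$ equal to $\pm(\kappa_j,\tau_j)$ come from $y_{k_j}\overline{y_{l_j}}$ and its conjugate. Thus, apart from these terms and the diagonal terms $|y_k|^2$, each term which survives the integration in $x$ has a time frequency with a non-zero limit as $\eps\to0$. There are finitely many such terms, and they contribute $O_K(L^{-1})$ for small $\eps$. The remaining terms are
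\[
\frac\mu2\sum_k\frac{|y_k|^2}{\omega_k}
+\sum_{j=1}^J\frac{3a_j^2}{4(\omega_{k_j}\omega_{l_j})^{1/2}}\,
\Re\Bigl(y_{k_j}\overline{y_{l_j}}\,e^{-i\theta_j}\frac1L\int_Ie^{i(\tau_j^\eps-\tau_j)t}\,dt\Bigr).
\]
By \eqref{equ:tune}, the last average is $e^{i\sigma_j\eps^2t_0}+o(1)$ for fixed $L$, uniformly in $t_0\le s_1\eps^{-2}$. By \eqref{equ:amp}, the displayed expression is $\frac\mu2\langle Dy,y\rangle+h_c(\eps^2t_0,y)+o(1)$. Choosing $L$ large and then $\eps$ small proves \eqref{equ:claim}.

\emph{Step 4: Iteration.}
By \eqref{equ:step} and \eqref{equ:claim}, the maps $g_{[jL,(j+1)L]}$ satisfy the hypothesis of Lemma \ref{lem:euler} for the vector field of $h_{c,\mu}$, with step size $\eps^2L$. The error there can be made as small as we wish. The lemma gives existence and convergence at the times $jL$, and Step 2 covers the intermediate times. The $L^4$ bound follows by summing the bounds from Step 2.
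\end{proof}

\subsection{Removing the mean of the potential}
The term $\frac\mu2\langle Dy,y\rangle$ comes from the mean of $W^2$, and it cannot be made small compared with the control. We make it large and pass to a rotating frame. For trigonometric $c$, define
\[
c^\mu_{kl}(s)=c_{kl}(s)\,e^{i\mu s(\omega_k^{-1}-\omega_l^{-1})}.
\]
Then $c^\mu$ is trigonometric, and $M(c^\mu)=M(c)$ does not depend on $\mu$.

\begin{prop}\label{prop:mass}
For trigonometric $c$ and $s_0>0$,
\[
e^{i\mu s_0D}F_{c^\mu,\mu}(s_0)\longrightarrow F_c^*(s_0)\quad\text{in }\cM(H)\text{ as }\mu\to\infty.
\]
\end{prop}

\begin{proof}
In the variable $e^{i\mu sD}y$, the vector field is
\[
e^{i\mu sD}X_\res e^{-i\mu sD}+X_{h_c(s,\cdot)}.
\]
It is bounded in $\cM(H)$, uniformly in $s$ and $\mu$. Its flow over $[s,s+\ell]$ is therefore the identity plus the integral of the vector field over that interval, up to $O(\ell^2)$. By Lemma \ref{lem:res}(ii), this flow equals
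\[
\id+\ell\bigl(X_*+X_{h_c(s,\cdot)}\bigr)+O(\ell^2)+o_{\mu\to\infty}(1)
\]
in each seminorm, uniformly in $s$. Take $\ell$ small with $s_0/\ell$ an integer, then take $\mu$ large, and apply Lemma \ref{lem:euler}.
\end{proof}

\section{Reachable maps}\label{sec:reach}

Let $\cS$ be the closure in $\cM(H)$ of the set of maps $F_c^*(s_0)$, with $c$ trigonometric and $s_0>0$. By Gronwall's inequality, $F_c^*(s_0)$ depends continuously on $c$ in the $L^1(0,s_0)$ norm. We therefore obtain the same closure if we use piecewise constant controls. These can be concatenated, so $\cS$ is a closed semigroup containing the identity.

For any closed semigroup $\Gamma\subset\cM(V)$ containing the identity, define
\[
\cT\Gamma=\Bigl\{X\in\cM(V):\ X=\lim_{t\to0^+}\frac{g_t-\id}t\text{ for some }g_t\in\Gamma\Bigr\}.
\]
Lemma \ref{lem:cone} shows that $\cT\Gamma$ is a closed convex cone, that it is invariant under the invertible elements of $\Gamma$, and that the forward flows of its elements belong to $\Gamma$. We use these facts throughout the section.

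\subsection{Unitary maps and one nonlinear map}
We extend unitary maps of $E_m$ to $H$ by the identity on $E_m^\perp$.

\begin{prop}\label{prop:gates}
The semigroup $\cS$ contains the unitary group of every $E_m$. It also contains the flow of the Hamiltonian $|y_0|^4$ for all positive times.
\end{prop}

\begin{proof}
For a constant control $c$ and any $a>0$ we have $X_*+aX_{h_c}\in\cT\cS$. Dividing by $a$ and letting $a\to\infty$ gives $X_{h_c}\in\cT\cS$. Thus $\cS$ contains $SU(2)$ acting on the two modes of any simple pair. These groups generate the special unitary group of any finite connected set of modes.

By Lemma \ref{lem:simple}, every finite set of modes lies in a finite connected one. So $\cS$ contains the special unitary group of each $E_m$. If $U$ is unitary on $E_m$ with determinant $e^{i\theta}$, we extend it by the scalar $e^{-i\theta/p}$ on $p$ further modes. These extensions have determinant one and converge to $U$ in operator norm as $p\to\infty$. This proves the first assertion.

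Let $V_m=E_m\cap e_0^\perp$, and let $dU$ be the Haar probability measure on the unitary group of $V_m$. Since $X_*\in\cT\cS$, the closed convex cone $\cT\cS$ contains
\[
X_m(y)=\int U^{-1}X_*(Uy)\,dU.
\]
Fix $\rho,\eta>0$. By Lemma \ref{lem:res}, there is $K$ such that for $\|y\|\le\rho$,
\[
\|X_*(Uy)-X_*(y_0e_0)\|\le\eta+C_\rho\|\Pi_K(Uy-y_0e_0)\|.
\]
For $m\ge K$, invariance of the Haar measure gives
\[
\int\|\Pi_K(Uy-y_0e_0)\|^2\,dU\le\rho^2\,\frac{\dim E_K}{\dim V_m},
\]
which tends to zero as $m\to\infty$. Each $U$ fixes $X_*(y_0e_0)\in\bC e_0$. Hence $X_m(y)\to X_*(y_0e_0)$ uniformly on bounded sets, and the convergence holds in $\cM(H)$ by \eqref{equ:poly}. By Lemma \ref{lem:res}(iii), the limit is the vector field of $\frac3{32}|y_0|^4$. This proves the second assertion.
\end{proof}

\subsection{Generation in finite dimensions}

\begin{prop}\label{prop:generate}
Let $\Gamma\subset\cM(E_n)$ be the closed semigroup generated by the unitary maps, the translations, and the flow of $|y_0|^4$ for positive times. Then $\Gamma$ contains every compactly supported Hamiltonian diffeomorphism of $E_n$.
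\end{prop}

\begin{proof}
Let $\cC$ be the set of smooth functions $h$ on $E_n$ with $X_h\in\cT\Gamma$. It is a convex cone, closed in $C^\infty_{\mathrm{loc}}$. It is invariant under composition with symplectic maps $g$ such that $g^{\pm1}\in\Gamma$. It contains all affine functions, all Hermitian forms, and $|y_0|^4$. By Lemma \ref{lem:cone}(iii), it suffices to show that $\cC$ contains every smooth function.

Write $y_0=q+ip$. For $a\in\bR$,
\[
|y_0+a|^4=|y_0|^4+4aq|y_0|^2+4a^2q^2+2a^2|y_0|^2+4a^3q+a^4
\]
belongs to $\cC$. The last three terms can be subtracted, so
\begin{equation}\label{equ:shift}
|y_0|^4+4aq|y_0|^2+4a^2q^2\in\cC.
\end{equation}
Dividing by $a^2$ and letting $a\to\infty$ gives $q^2\in\cC$. A rotation gives $p^2\in\cC$. Since $-q^2=p^2-|y_0|^2$, we conclude that $\pm q^2,\pm p^2\in\cC$. Their flows generate $SL_2(\bR)$, so $\Gamma$ contains the dilations $(q,p)\mapsto(bq,p/b)$ for all $b>0$.

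We can now also subtract the last term of \eqref{equ:shift}. Dividing by $|a|$ and letting $a\to\pm\infty$ gives $\pm(q^3+qp^2)\in\cC$. Composing with a dilation, dividing by $b^3$ and letting $b\to\infty$ gives $\pm q^3\in\cC$.

Suppose that $\pm q^d\in\cC$ for some $d\ge3$. Then $\Gamma$ contains the shears $(q,p)\mapsto(q,p+tq^{d-1})$ for all real $t$. Hence $\pm(p+tq^{d-1})^2\in\cC$. Dividing by $t^2$ and letting $t\to\infty$ gives $\pm q^{2d-2}\in\cC$. The closed vector space $\cC\cap(-\cC)$ thus contains arbitrarily high powers of $q$.

This vector space is invariant under translations, and hence under differentiation, so it contains all powers of $q$. By unitary invariance it contains all powers of all real linear forms on $E_n$. These span the polynomials, which are dense in $C^\infty_{\mathrm{loc}}$.
\end{proof}

\subsection{Translations from a reservoir mode}
The maps in $\cS$ preserve the norm, so $\cS$ contains no translations. We obtain them by working far from the origin. Fix $k_*\in\bZ^3$ with $|k_*|>n$, and let $\mathsf t_B(y)=y+Be_{k_*}$ for $B>0$.

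\begin{prop}\label{prop:reservoir}
Let $\psi$ be a compactly supported Hamiltonian diffeomorphism of $E_n$, and set $\Psi=\psi\circ\Pi_n+\Pi_n^\perp$. For all $r\ge0$ and $\delta>0$ there are $B>0$, $s_0>0$ and a trigonometric control $c$ such that
\[
\bigl\|\mathsf t_B^{-1}\circ F_c^*(s_0)\circ\mathsf t_B-\Psi\bigr\|_{r,1}<\delta.
\]
\end{prop}

\begin{proof}
Extend the generators in Proposition \ref{prop:generate} to $H$ by the identity on $E_n^\perp$. The unitary maps and the quartic flows belong to $\cS$ by Proposition \ref{prop:gates}, and they commute with $\mathsf t_B$.

For $a\in E_n$, define the skew-adjoint operator
\[
A_ay=\langle y,e_{k_*}\rangle a-\langle y,a\rangle e_{k_*}.
\]
Then $e^{A_a/B}\in\cS$ by Proposition \ref{prop:gates}, and
\[
e^{A_a/B}(y+Be_{k_*})-Be_{k_*}=y+a+O\bigl(B^{-1}(1+\|y\|)\bigr).
\]
So the affine map $\mathsf t_B^{-1}e^{A_a/B}\mathsf t_B$ converges in $\cM(H)$ to translation by $a$ as $B\to\infty$.

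Approximate $\psi$ by a finite composition of generators, using Proposition \ref{prop:generate}. In this composition replace each translation by the corresponding map $e^{A_a/B}$. Since composition is continuous, for large $B$ we obtain $G\in\cS$ with $\|\mathsf t_B^{-1}G\,\mathsf t_B-\Psi\|_{r,1}<\delta$. With $B$ now fixed, we approximate $G$ on $\B_{B+1}$ by a map $F_c^*(s_0)$, using the definition of $\cS$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}
By the extension after restriction principle, we may assume that $\psi$ is a compactly supported Hamiltonian diffeomorphism. Let $\eta>0$ be small, and take $B$, $s_0$ and $c$ from Proposition \ref{prop:reservoir} with error $\eta$.

We use twice the following consequence of almost periodicity. Given finitely many real numbers $\beta_j$, the set of $t$ for which all $|e^{-it\beta_j}-1|<\eta$ is relatively dense in $\bR$. By this fact and Proposition \ref{prop:mass}, we can fix $\mu\ge M(c)$ such that
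\begin{equation}\label{equ:mu}
\bigl\|\mathsf t_B^{-1}e^{i\mu s_0D}F_{c^\mu,\mu}(s_0)\,\mathsf t_B-\Psi\bigr\|_{r,1}<\eta,\qquad
\bigl\|(e^{-i\mu s_0D}-I)\Pi_n\bigr\|<\eta.
\end{equation}
By the same fact, there is $C$ such that for every $R$ we can choose $T\in[s_0R^{-2},s_0R^{-2}+C]$ with $\|(e^{-iT\Lambda}-I)\Pi_n\|<\eta$.

Apply Proposition \ref{prop:average} to $c^\mu$ and $\mu$, with $\eps=R$, $s_1=s_0+1$ and $\rho=B+1$. Define
\[
\Theta=e^{-i(T\Lambda+\mu s_0D)},\qquad
u_*=R(w_R+Be_{k_*}),\qquad
u^*=R\bigl(e^{-iT\Lambda}w_R+B\Theta e_{k_*}\bigr).
\]
For small $R$ we have $\Pi_nu_*=\Pi_nu^*=0$. The solution with data $u_*+Rv$, $v\in\B$, corresponds to $y^0=\mathsf t_B(v)\in\B_\rho$. It exists on $[0,T]$, and its norm is at most $R(\|w_R\|+\rho+1)$. Since $\|w_R\|_{\cH^\alpha}\lesssim R^{-4\alpha/3}|\log R|^\alpha$, this proves (i).

We have $R^2T\to s_0$ as $R\to0$. Hence $y(T)\to F_{c^\mu,\mu}(s_0)(\mathsf t_Bv)$ in $C^r(\B)$. Moreover,
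\[
\frac{\Phi(T)(u_*+Rv)-u^*}R=\Theta\bigl(e^{i\mu s_0D}y(T)-Be_{k_*}\bigr).
\]
By \eqref{equ:mu}, for small $R$ the right-hand side is within $2\eta$ of $\Theta\Psi(v)$ in $C^r(\B)$. Finally, $\|(\Theta-I)\Pi_n\|<2\eta$. So the left-hand side of \eqref{equ:main} is at most $C_{r,\psi}\eta$, and we choose $\eta$ to make this less than $\delta$. \qed

\begin{rmk}\label{rmk:regular}
The triples constructed in this proof are regular, by the last assertion of Proposition \ref{prop:average}.
\end{rmk}

\subsection{Proof of Theorem \ref{thm:closure}}
Let $\psi$ be a symplectomorphism of $E_m$ with $m\ge n$. Apply Theorem \ref{thm:main} with $m$ in place of $n$, and then apply $\Pi_n$ in \eqref{equ:main}. Since $\Pi_nu^*=0$ and $\Pi_n\Theta\Pi_m^\perp=0$, Remark \ref{rmk:regular} shows that $\cG_n\subset\overline{\cF_n}$. By Theorem \ref{thm:main}(i), the balls used can be kept in any neighborhood of the origin.

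For the reverse inclusion, let $(u_*,R,T)$ be regular. We claim that
\begin{equation}\label{equ:galerkin}
\sup_{z\in\B_R(u_*)}\|\Pi_n\Phi(T)z-\Pi_n\Phi_N(T)z\|\longrightarrow0\qquad\text{as }N\to\infty.
\end{equation}
A quantitative version is proved in \cite{Men}. We include a short argument for this qualitative one.

Let $z_j\in\B_R(u_*)$ converge weakly to $z$, and let $N_j\to\infty$. We allow $N_j=\infty$, with $P_\infty=I$ and $\Phi_\infty=\Phi$. By regularity and Proposition \ref{prop:str}, the solutions $\Phi_{N_j}(t)z_j$ are bounded in $C([0,T];H)$. By the equation, they are equicontinuous with values in $H^{-2}$. Along a subsequence they therefore converge in $C([0,T];H^{-1/2})$.

The corresponding functions $P_{N_j}u_j$ converge in $L^2_{t,x}$ and are bounded in $L^4_{t,x}$. So they converge in $L^3_{t,x}$ to a function in $L^4_{t,x}$, and we may pass to the limit in the equation. By Proposition \ref{prop:str} and uniqueness, the limit is the solution with data $z$. Thus $\Pi_n\Phi_{N_j}(T)z_j\to\Pi_n\Phi(T)z$. Applying this both with finite $N_j$ and with $N_j=\infty$, and using the weak compactness of the ball, proves \eqref{equ:galerkin}.

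For $m\ge\max(n,2N)$, the map
\[
\psi(v)=R^{-1}\Phi_N(T)(\Pi_mu_*+Rv)
\]
is a symplectomorphism of $E_m$. It satisfies $\Pi_n\psi(\Pi_mv)=R^{-1}\Pi_n\Phi_N(T)(u_*+Rv)$. By \eqref{equ:galerkin}, we conclude that $\cF_n\subset\overline{\cG_n}$. \qed

\subsection{Proof of Corollary \ref{cor:main}}
For (i), enlarge $n$ so that $\dim_\bC E_n>d$. Abbondandolo and Matveyev \cite[Theorem 2]{AMat}, building on work of Guth \cite{Guth}, construct symplectic embeddings of the open unit ball of $E_n$ whose projection to $V$ has arbitrarily small $2d$-dimensional volume. After rescaling, we obtain an embedding $\psi$ of the ball of radius $2$ such that the compact set $\Pi_V\psi(\B\cap E_n)$ has volume less than $\delta$. A small neighborhood of this set also has volume less than $\delta$. The claim follows from Theorem \ref{thm:main} and Remark \ref{rmk:regular}.

For (ii), every $v\in\B$ satisfies $v_k\to0$ as $|k|\to\infty$. Hence there is $k$ with $\nu\{|v_k|>\delta/2\}<\delta$. Take $m\ge\max(n,|k|)$, and let $\psi$ be a unitary map of $E_m$ with $\psi e_k=e$. Then $\langle\psi\Pi_mv,e\rangle=v_k$, and we apply Theorem \ref{thm:main} with error $\delta/2$. \qed

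\appendix

\section{Standard approximation arguments}\label{app}

In this appendix $V$ is $H$ or $E_n$, and balls are taken in $V$.

\begin{lem}\label{lem:euler}
Let $s\mapsto X(s)$ be a continuous curve in $\cM(V)$, defined for $0\le s\le s_1$. Suppose that its flow $F(s)$ maps $\B_\rho$ into $\B_{\rho'-1}$ for all such $s$. For every $r\ge0$ and $\delta>0$ there is $\eta>0$ with the following property. Suppose that $0<\ell\le\eta$ and that the smooth maps $g_j:\B_{\rho'}\to V$ satisfy
\[
\|g_j-\id-\ell X(j\ell)\|_{r,\rho'}\le\eta\ell\qquad\text{for }0\le j\ell<s_1.
\]
Then for $j\ell\le s_1$ the composition $g_{j-1}\circ\dots\circ g_0$ is defined on $\B_\rho$, and
\[
\|g_{j-1}\circ\dots\circ g_0-F(j\ell)\|_{r,\rho}\le\delta.
\]
\end{lem}

\begin{proof}
First let $r=0$. Uniformly in $j$ and on $\B_\rho$, we have
\[
F((j+1)\ell)=F(j\ell)+\ell X(j\ell)\circ F(j\ell)+o(\ell).
\]
Let $d_j$ be the error after $j$ steps. The fields $X(s)$ are uniformly Lipschitz on $\B_{\rho'}$. So, as long as $d_j\le1$,
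\[
d_{j+1}\le(1+C\ell)d_j+(\eta+o(1))\ell.
\]
The discrete Gronwall inequality gives the claim.

For general $r$, the chain rule expresses the $r$-jet of $g\circ f$ at a point as a function $\hat g$ of the $r$-jet of $f$ at that point. The assignment $g\mapsto\hat g$ is linear and takes the identity to the identity. On bounded sets of jets with value in $\B_{\rho'}$, we have $\|\hat g\|\lesssim\|g\|_{r,\rho'}$. The fields $\hat X(s)$ are uniformly Lipschitz on bounded sets, and their flow is $\hat F(s)$. The jets of $F(s)$ on $\B_\rho$ are bounded, by Gronwall's inequality. The argument for $r=0$ therefore applies in the Banach space of jets.
\end{proof}

\begin{lem}\label{lem:cone}
Let $\Gamma\subset\cM(V)$ be a closed semigroup containing the identity.
\begin{enumerate}
\item[(i)] $\cT\Gamma$ is a closed convex cone.
\item[(ii)] If $g,g^{-1}\in\Gamma$ and $X\in\cT\Gamma$, then $(dg)^{-1}X\circ g\in\cT\Gamma$.
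\item[(iii)] Let $X(s)$, $0\le s\le s_1$, be a continuous curve in $\cT\Gamma$. If its flow $F(s)$ exists and is bounded on bounded sets, uniformly in $s$, then $F(s_1)\in\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a metric defining the topology of $\cM(V)$. Then $X\in\cT\Gamma$ if and only if the distance from $X$ to $t^{-1}(\Gamma-\id)$ tends to zero as $t\to0^+$. These distances are $1$-Lipschitz functions of $X$. Hence $\cT\Gamma$ is closed, and the convergence is uniform on compact subsets of $\cT\Gamma$.

Positive multiples are obtained by rescaling $t$. For sums we use
\[
\frac{g_t\circ g_t'-\id}t=\frac{g_t-\id}t\circ g_t'+\frac{g_t'-\id}t
\]
and the continuity of composition. This proves (i). Part (ii) follows by applying Taylor's formula to $g^{-1}\circ g_t\circ g$.

For (iii), take $\ell$ small with $s_1/\ell$ an integer. The uniform convergence just noted provides $g_j\in\Gamma$ which satisfy the hypothesis of Lemma \ref{lem:euler}. Their composition belongs to $\Gamma$ and approximates $F(s_1)$ in any given seminorm.
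\end{proof}

\end{document}
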